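\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}\newcommand{\Prob}{\mathbf P}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}\newcommand{\F}{\mathbf F}
\newcommand{\Var}{\operatorname{Var}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Per}{\operatorname{Per}}\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dif}{\mathrm d}\newcommand{\ii}{\mathrm i}
\newcommand{\cK}{\mathcal K}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}

\title{The non-Hermitian minor process at the optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
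\begin{document}

\begin{abstract}
For a complex i.i.d.\ matrix whose entry law has a mildly regular density, we prove the joint central limit theorem for the linear eigenvalue statistics of its principal minors for all test functions in $H^1$. This regularity is optimal; two derivatives were required before, even for a single matrix. For real matrices we reach $H^{1+\delta}$. The proof also shows that the number variance of complex i.i.d.\ matrices has the conjectured order $\sqrt N$.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be an $N\times N$ matrix with centered i.i.d.\ entries of variance $1/N$, and let $\sigma_i^{(k)}$ be the eigenvalues of its lower right $k\times k$ corner $X^{(k)}$. We ask for which functions $f$ the statistics
\[
L_k(f):=\sum_{i=1}^k f\big(\sqrt{N/k}\,\sigma_i^{(k)}\big)-\E\sum_{i=1}^k f\big(\sqrt{N/k}\,\sigma_i^{(k)}\big)
\]
satisfy a joint central limit theorem (CLT). The scaling places every spectrum near the unit disk $\mathbf D$.

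For the minors of a Wigner matrix the joint CLT is due to Borodin \cite{Bor}. There the limiting variance is finite on $H^{1/2}$, and the regularity needed for one matrix has been lowered in several steps; see \cite{SW}. Landon and Sosoe \cite{LS} reached $H^{1/2+\delta}$ in the bulk for smooth entry densities, and Zhang \cite{Z} did so for Gaussian $\beta$-ensembles.

In the non-Hermitian case the natural space is $H^1$, as Rider and Vir\'ag \cite{RV} found for the complex Ginibre ensemble. Other entry laws were first treated for analytic $f$ \cite{RS} or under four matching moments \cite{Ko}. Cipolloni, Erd\H os and Schr\"oder proved the general CLT for $f\in H^{2+\delta}$ \cite{CES1,CES2}, and for $f\in H^2$ on mesoscopic scales \cite{CES3}. Cipolloni, Erd\H os and Kolupaiev \cite{CEK} obtained the joint CLT for minors of size $k\ge c_0N$ with the same regularity. Rougher functions have been studied through the number of eigenvalues in a domain. Its variance is expected to be of order $\sqrt N$, and \cite{CEKh} bounds it by $N^{1-1/40+o(1)}$ for complex matrices. Lachi\`eze-Rey \cite{LR} obtained an almost optimal bound for disks in a range of small radii, after averaging over the center.

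The following special case of our results closes both gaps.

\begin{theorem}
Let $X$ be a complex i.i.d.\ matrix whose entry law is fixed, has all moments and has a bounded density. Then $\Var L_k(f)\le C\int|\nabla f|^2$ for all $k$ and all $f\in H^1(\C)$. For $f_i\in H^1(\C)$, the variables $L_{k_i}(f_i)$ are asymptotically jointly Gaussian whenever all $k_i\to\infty$. The number of eigenvalues of $X$ in a smooth domain $U\Subset\mathbf D$ has variance of order $\sqrt N$.
\end{theorem}

The earlier proofs estimate the integrand in Girko's formula, which contains $\Delta f$. We instead bound the moments of $L_N(f)$ by a constant times higher Ginibre moments, with an additive error $N^{-D}$ that absorbs any polynomial size of $\Delta f$. Along an interpolation to the Ginibre ensemble, the derivative of a moment is a sum of derivatives in single matrix entries. Since the spectrum is invariant under rotations, these can be exchanged, to all orders in $N^{-1/2}$, for rotation invariant differential operators. Gaussian integration by parts turns the latter into weights of size $O(1)$. The expansion works because the moments, after averaging over a few rows, are smooth in the entries on a scale much larger than $N^{-1/2}$.

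Several ingredients have precedents. Moment matching comes from \cite{TV}; matching many moments with a Gaussian divisible law also appears in \cite[Lemma 3.5]{EK}. Invariant polynomials indexed by graphs are used in \cite{KMW} for detection problems. Proving delocalization by comparing one coordinate with a few others is an idea of \cite{RuV}, and densities of projections are bounded through the Brascamp--Lieb inequality in \cite{RuV2}. Commutator bounds for determinantal cumulants appear in \cite{BD}.

\subsection*{Notations and conventions}
We write $\|\cdot\|_p$ for the $L^p(\Prob)$ norm and $a\lesssim b$ for $a\le Cb$. Constants may depend on all fixed parameters, but not on $N$. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every fixed $D$. An event holds \emph{with very high probability} (w.v.h.p.) if its complement has negligible probability, and $a\prec b$ means that $|a|\le N^\xi b$ w.v.h.p.\ for every fixed $\xi>0$. Finally, $\phi_\epsilon$ is a standard mollifier at scale $\epsilon$.

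\section{Main results}

Let $\F=\R$ if $\beta=1$ and $\F=\C$ if $\beta=2$. The entries of $X$ are independent copies of $N^{-1/2}\chi$.

\begin{assumption}\label{ass}
The $\F$-valued variable $\chi$ does not depend on $N$ and has all moments. It satisfies $\E\chi=0$, $\E|\chi|^2=1$, and $\E\chi^2=0$ if $\beta=2$. It has a density $\rho\in L^{1+\mathfrak a}(\F)$ for some $\mathfrak a\in(0,1]$.
\end{assumption}

This is the assumption of \cite{CEK}, except that there the law may vary with $N$. It is in force throughout. Some regularity of the law is needed for $H^1$: if $\chi$ has atoms, then $L_k(f)$ is not determined by the class of $f$ in $H^1$.

\subsection{CLT for the minor process}
By linearity we take real-valued test functions. For $\beta=1$ we may also assume $f(\bar z)=f(z)$. For $0<r\le1$ and $z^\sharp:=z/\max(1,|z|^2)$, set
\begin{align*}
\Theta_r(z,w)&:=-\tfrac12\log\Big(|1-rz^\sharp\overline{w^\sharp}|^2-r^2(1-|z|^2)_+(1-|w|^2)_+\Big),\\
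\mathcal C_r(f,g)&:=\frac1{4\beta\pi^2}\iint\Delta f(z)\Delta g(w)\Theta_r(z,w)\,\dif^2z\,\dif^2w+\kappa_4r^2\,\mathfrak m(f)\mathfrak m(g).
\end{align*}
Here $\kappa_4:=\E|\chi|^4-1-2/\beta$, and $\mathfrak m(f)$ is the mean of $f$ over $\mathbf D$ minus its mean over $\partial\mathbf D$. This is the covariance of \cite[Appendix A.1]{CEK} in our scaling. It depends only on the values of $f,g$ on $\overline{\mathbf D}$, and we will see that it extends continuously to $H^1(\C)$.

\begin{theorem}[CLT]\label{thm:clt}
Fix $f_1,\dots,f_n\in H^1(\C)$ if $\beta=2$, and $f_1,\dots,f_n\in H^{1+\delta}(\C)$ with $\delta>0$ if $\beta=1$. As $k_1\to\infty$, uniformly in $k_1\le\dots\le k_n\le N$,
\begin{equation}\label{eq:wick}
\E\prod_{i=1}^nL_{k_i}(f_i)=\sum_{\text{\rm pairings }\pi}\ \prod_{\{i<j\}\in\pi}\mathcal C_{\sqrt{k_i/k_j}}(f_i,f_j)+o(1).
\end{equation}
If all $f_i\in H^{1+\delta}(\C)$ and $k_1\ge c_0k_n$ for a fixed $c_0>0$, the error is $O(k_1^{-c})$ for some $c>0$.
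\end{theorem}

For $\beta=2$ and $f$ supported in $\mathbf D$ we have $\mathcal C_1(f,f)=\frac1{4\pi}\int|\nabla f|^2+\kappa_4\mathfrak m(f)^2$, so $H^1$ is optimal. For $\beta=1$ we do not reach the endpoint $\delta=0$. The loss comes from our estimate for the real Ginibre ensemble.

\subsection{Bounds on all scales}

\begin{theorem}\label{thm:bound}
Fix $p\ge1$ and $\delta,\xi>0$. For all $N\ge1$, with $C$ independent of $f$,
\begin{align}
\|L_N(f)\|_p&\le C\|\nabla f\|_{L^2},&&f\in H^1(\C),&&\beta=2,\label{eq:H1}\\
\|L_N(f)\|_p&\le CN^\xi\|f\|_{H^{1+\delta}},&&f\in H^{1+\delta}(\C),&&\beta=1.\label{eq:Hd}
\end{align}
\end{theorem}

The right side of \eqref{eq:H1} is invariant under translations and dilations. Hence, by density, for $\beta=2$ the mesoscopic CLT \cite[Theorem 2.5]{CEK} also extends from $H^2_0$ to $H^1(\C)$.

\begin{theorem}[Number variance]\label{thm:number}
Let $\beta=2$ and fix $p\ge1$. Uniformly in $N$ and in Borel sets $U\subset\C$ of finite area and perimeter,
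\[
\|L_N(\mathbf 1_U)\|_p\lesssim1+N^{1/4}\Per(U)^{1/2}.
\]
If $U$ is a fixed bounded Lipschitz domain whose boundary meets the open unit disk, then $c\sqrt N\le\Var L_N(\mathbf 1_U)\le C\sqrt N$ for large $N$.
\end{theorem}

These results rest on the following comparison. Put $\|h\|_*:=\|\nabla h\|_{L^\infty}+\|\nabla^2h\|_{L^\infty}$, and let $L_N^{\rm Gin}$ be the statistic of the Ginibre ensemble with the same $\beta$.

\begin{theorem}[Comparison]\label{thm:comp}
Let $\beta\in\{1,2\}$. For all $p,D\ge1$ there are $q,C$, depending also on the law of $\chi$, such that for all $N$ and $h\in C^2(\C)$
\[
\|L_N(h)\|_p\le C\|L_N^{\rm Gin}(h)\|_q+CN^{-D}\|h\|_*.
\]
\end{theorem}

\section{Proof strategy}

\subsection{Girko's formula and standard inputs}
Let $\mathcal M$ be the class of matrices with independent entries, with one law on the diagonal and one off it, both as in Assumption~\ref{ass} with uniform constants. For $X\in\mathcal M$, fixed $j,k$, $|z|\le4$ and $\epsilon\ge N^{-1/4}$, w.v.h.p.
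\begin{equation}\label{eq:std}
\|X\|\le3,\qquad N^{-1}\Tr(X^*)^jX^k=\delta_{jk}+o(1),\qquad\#\{i:s_i(X-z)\le\epsilon\}\lesssim N\epsilon,
\end{equation}
where $s_i$ are the singular values. The first two statements are classical consequences of the moment method, and the third follows from the local law \cite[Theorem 3.2]{CEK}. The law of the diagonal is irrelevant, since the diagonal has norm $\prec N^{-1/2}$.

Set $\ell_z:=\log|\det(X-z)|$. If a principal block of fixed size (possibly empty) is replaced by a deterministic matrix $B$, then for fixed $q$ and $|z|\le4$
\begin{equation}\label{eq:log}
\|\ell_z\|_q\lesssim N^2(1+\|B\|).
\end{equation}
The positive part of $\ell_z$ is trivial. For the negative part, permute the columns so that the new diagonal avoids the block. The ratio of two consecutive leading minors is then an entry of $X$ minus a quantity independent of that entry. Since $\rho\in L^{1+\mathfrak a}$, the negative part of its logarithm is $O(\log N)$ in $L^q$.

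Let $\|h\|_*\le1$. Subtract $h(0)$ and multiply by a cutoff that equals $1$ on $|z|\le3$ and vanishes for $|z|\ge4$. This changes $L_N(h)$ negligibly in every $L^p$. Then, for a constant $c=O(N)$,
\begin{equation}\label{eq:F}
F(X):=\sum_{\sigma\in\Spec X}h(\sigma)-c=\frac1{2\pi}\int\Delta h(z)\,\ell_z\,\dif^2z-c.
\end{equation}
An \emph{observable of degree $p$} is an integral of products $\ell_{z_1}\cdots\ell_{z_k}$, with $0\le k\le p$ and $|z_i|\le4$, against signed measures of total variation $O(N^p)$. Thus $F^p$ is an observable of degree $p$.

\subsection{Comparison with the Ginibre ensemble}
Let $t\in(0,1)$, let $\chi_0$ be bounded with the same first two moments as $\chi$, and let $g$ be an independent standard $\F$-valued Gaussian. For $\theta\in[0,1]$ let $A_\theta$ have i.i.d.\ entries distributed as $\sqrt{(1-t)/N}\,(\theta\chi_0+\sqrt{1-\theta^2}\,g)$. With independent Ginibre matrices $G,G'$ put
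\[
X_\theta:=A_\theta+\tau G+\tau G',\qquad\tau:=\sqrt{t/2}.
\]
Thus $X_0$ is a Ginibre matrix.

\begin{proposition}\label{prop:match}
For all $p,D$ there are $t$ and $\chi_0$ such that $\E\Phi(X)=\E\Phi(X_1)+O(N^{-D})$ for all observables $\Phi$ of degree $p$.
\end{proposition}

\begin{proposition}\label{prop:step}
There is $\theta_*>0$, depending only on $t$ and $\chi_0$, such that for all $p,D$, all observables $\Phi$ of degree $p$ and all $|\theta-\theta'|\le\theta_*$,
\[
|\E\Phi(X_{\theta'})|\le2\|\Phi(X_\theta)\|_2+O(N^{-D}).
\]
\end{proposition}

Both proofs use a smoothing property. For an index set $S$ of fixed size write
\begin{equation}\label{eq:block}
X=\begin{pmatrix}B&R\\Y&\hat X\end{pmatrix},\qquad B=X_{SS}.
\end{equation}
Let $\mathcal M_g\subset\mathcal M$ consist of the matrices whose off-diagonal entries have an independent Gaussian summand $cN^{-1/2}g$, with $c>0$ fixed. Write $R=R_0+R_g$, where $R_g$ collects these summands.

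\begin{proposition}\label{prop:smooth}
Let $X\in\mathcal M_g$ and $|z_1|,\dots,|z_p|\le4$. There is an event $\Omega$ of very high probability, determined by $(\hat X,Y,R_0)$, on which $W(B):=\E_{R_g}\prod_i\ell_{z_i}$ is smooth for $\|B\|\le N^{-1/4}$. For each multi-index $\alpha$, uniformly in such deterministic $B$ and in the $z_i$,
\[
\|\mathbf 1_\Omega\,\partial^\alpha W(B)\|_2\lesssim N^{2p+|\alpha|/10}.
\]
\end{proposition}

The last input is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:gin}
Fix $q\ge2$ and $\xi>0$, and let $h\in H^1(\C)$ be smooth and bounded.

\emph{(i)} For $\beta=2$, $\|L^{\rm Gin}_N(h)\|_q\lesssim\|\nabla h\|_{L^2}$ and $\|L^{\rm Gin}_N(h)\|_q\lesssim\|h\|_{L^\infty}+\sqrt N\|h\|_{L^2}$. Also $\Var L_N^{\rm Gin}(\mathbf 1_U)\gtrsim\sqrt N$ for a domain $U$ as in the second part of Theorem~\ref{thm:number}.

\emph{(ii)} For $\beta=1$, $\|L^{\rm Gin}_N(h)\|_q\lesssim N^\xi(\|\nabla h\|_{L^2}+\|h\|_{L^\infty})$.
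\end{proposition}

\section{CLT for minors: Proof of Theorems \ref{thm:clt}--\ref{thm:comp}}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
We may assume that $p$ is even, $\|h\|_*=1$ and $N$ is large. Take $t,\chi_0$ from Proposition~\ref{prop:match} with precision $N^{-pD}$. Apply Proposition~\ref{prop:step} to $F^p,F^{2p},F^{4p},\dots$ on $\lceil1/\theta_*\rceil$ consecutive intervals. With $q:=2^{\lceil1/\theta_*\rceil}p$ this gives
\begin{equation}\label{eq:two}
\|F(X_1)\|_p\lesssim\|F(X_0)\|_q+N^{-D},\qquad\|F(X_0)\|_p\lesssim\|F(X_1)\|_q+N^{-D}.
\end{equation}
Choose $c$ in \eqref{eq:F} so that $\E F(X_0)=0$, and use the first inequality and Proposition~\ref{prop:match}.
\end{proof}

Note that, for given $t$ and $\chi_0$, \eqref{eq:two} holds for every even $p$ and every $D$.

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Let $\beta=2$, and let $\nu$ be the expected counting measure of $\Spec X$. Suppose an eigenvalue lies within $r$ of $z$. Then some row of $X-z$ is within $\sqrt Nr$ of the span of the others. A unit normal to that span has a coordinate of size at least $N^{-1/2}$. So the corresponding entry of $\sqrt NX$ lies in a disk of radius $N^{3/2}r$ determined by the other entries. Hence the event that $\rho\le M$ at all entries of $\sqrt NX$ contributes at most $MN^5$ times Lebesgue measure to $\nu$. Its complement has probability $O(N^2M^{-\mathfrak a})$. Optimizing in $M$ gives $\nu(A)\lesssim N^5|A|^{\mathfrak a/(1+\mathfrak a)}$ for Borel sets $A$. Thus $L_N$ is defined on Lebesgue classes, and integrating over level sets yields
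\begin{equation}\label{eq:rough}
\|L_N(u)\|_p\lesssim N^5\|u\|_{L^s},\qquad s:=2p(1+\mathfrak a)/\mathfrak a.
\end{equation}
Let $\|\nabla f\|_{L^2}=1$ and $h=f*\phi_\epsilon$ with $\epsilon=N^{-3s}$. The Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN}
\|u\|_{L^s}^s\lesssim\|u\|_{L^2}^2\|\nabla u\|_{L^2}^{s-2},\qquad 2\le s<\infty,
\end{equation}
gives $\|f-h\|_{L^s}\lesssim N^{-6}$, while $\|h\|_*\lesssim\epsilon^{-2}$. So \eqref{eq:H1} follows from \eqref{eq:rough}, Theorem~\ref{thm:comp} with $D=6s$, and Proposition~\ref{prop:gin}(i).

For $\beta=1$ we may take $\delta<1$. Use $\|f-h\|_{L^\infty}\lesssim\epsilon^\delta\|f\|_{H^{1+\delta}}$ with $\epsilon=N^{-1/\delta}$, Theorem~\ref{thm:comp} and Proposition~\ref{prop:gin}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
The joint law does not depend on $N$, so let $N=k_n$. Suppose first that $k_1\ge c_0N$. By \cite[Theorem 2.2]{CEK} and homogeneity, \eqref{eq:wick} holds with error $O(N^{-c}\prod_i\|f_i\|_{H^3})$ for $f_i\in H^3$ supported in a fixed disk. Applied to the complex Ginibre ensemble, this and \eqref{eq:H1} show that the integral in $\mathcal C_r$ is a bounded form on $H^1$, uniformly in $r$. The functional $\mathfrak m$ is bounded by the trace inequality. For $\beta=2$, \eqref{eq:wick} now extends from $C_c^\infty$ to $H^1$ by \eqref{eq:H1} and H\"older's inequality.

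If $f_i\in H^{1+\delta}$ with $\delta<1$, cut $f_i$ off outside $|z|\le4$ at negligible cost, and mollify at scale $\epsilon=N^{-c'}$. The smooth part has $H^3$ norm $O(\epsilon^{-2})$, and the remainder has $H^{1+\delta/2}$ norm $O(\epsilon^{\delta/2})$. Choose $c'$ small, and then $\xi$ small in Theorem~\ref{thm:bound}. This proves \eqref{eq:wick} with a polynomial error for both values of $\beta$. In particular, all moments of $L_k(f_i)$ are bounded in $k$.

In general, pass to a subsequence along which all ratios $k_i/k_{i+1}$ converge. Suppose $k_i/k_{i+1}\to0$, and let $Z=\prod_{j>i}L_{k_j}(f_j)$. The matrix $X^{(k_{i+1})}$ contains $b=\lfloor k_{i+1}/k_i\rfloor$ disjoint diagonal blocks of size $k_i$, one of which is $X^{(k_i)}$. They are independent and are exchanged by permutations that preserve $Z$. By Bessel's inequality, $\Var\E[Z\mid X^{(k_i)}]\le\Var Z/b\to0$. So the left side of \eqref{eq:wick} factorizes asymptotically at $i$. So does the right side, because $\mathcal C_r(f,g)\to0$ as $r\to0$, first for smooth $f,g$ and then by density. This reduces the claim to the first case.
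\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:number}]
We may assume $\Per(U)\le N^2$. Let $h=\mathbf 1_U*\phi_\epsilon$ with $\epsilon=N^{-C}$. Since $\|\mathbf 1_U-h\|_{L^s}^s\lesssim\epsilon\Per(U)$, \eqref{eq:rough} gives $\|L_N(\mathbf 1_U-h)\|_p\lesssim1$ for large $C$. The function $h_1=h*\phi_{N^{-1/2}}$ satisfies
\[
\|\nabla h_1\|_{L^2}^2+N\|h-h_1\|_{L^2}^2\lesssim\sqrt N\Per(U).
\]
Proposition~\ref{prop:gin}(i) and Theorem~\ref{thm:comp} give the upper bound.

For the lower bound, choose $X_1$ by Proposition~\ref{prop:match} so that $F(X)$ and $F(X_1)$ have the same variance up to $O(1)$, and choose $c$ so that $\E F(X_1)=0$. By Proposition~\ref{prop:gin}(i) and the second inequality in \eqref{eq:two}, $\|F(X_1)\|_q\gtrsim N^{1/4}$ for some $q>2$. By the first one, $\|F(X_1)\|_{2q}\lesssim N^{1/4}$. Interpolating between $L^2$ and $L^{2q}$ gives $\|F(X_1)\|_2\gtrsim N^{1/4}$.
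\end{proof}

\section{Proof of Proposition \ref{prop:smooth}}

\subsection{Sums of kernels}
Let $\mathcal Z\subset\{|z|\le4\}$ be a set of $n$ points, closed under conjugation, and let $q(x):=\prod_{z\in\mathcal Z}(x-z)$. All estimates are uniform in $\mathcal Z$; no separation of the points is assumed. In the notation \eqref{eq:block} put
\[
V(z):=\binom{1}{-(\hat X-z)^{-1}Y},\qquad\Sigma(z):=B-z-R(\hat X-z)^{-1}Y,\qquad\cK_S:=\sum_{z\in\mathcal Z}\operatorname{Ran}V(z).
\]
Then $\det(X-z)=\det(\hat X-z)\det\Sigma(z)$ and $\operatorname{Ran}V(z)=(X-z)^{-1}\C^S$. The space $\cK_S$ depends only on $(\hat X,Y)$. We write $v_S$ and $\hat v$ for the restrictions of a vector to $S$ and to its complement, and $\hat\cK_S:=\{\hat v:v\in\cK_S\}$.

\begin{lemma}\label{lem:T}
Let $X\in\mathcal M$. W.v.h.p.\ the sum defining $\cK_S$ is direct, $|v|\lesssim|\hat v|$ on $\cK_S$, and the operator $T$ on $\cK_S$ that equals $z$ on $\operatorname{Ran}V(z)$ satisfies $\|T\|\lesssim1$.
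\end{lemma}

\begin{proof}
Let $v=\sum_zV(z)y_z$ and write $\sum_z\frac{q(x)}{x-z}y_z=\sum_{j<n}x^jc_j$. The $c_j$ determine the $y_z$, and $c_{n-1}=v_S$. Moreover
\[
q(\hat X)\hat v=-\sum_{j<n}\hat X^jYc_j.
\]
By \eqref{eq:std} and concentration of quadratic forms in $Y$, the Gram matrix of the columns of $Y,\hat XY,\dots,\hat X^{n-1}Y$ is $1+o(1)$ w.v.h.p. Hence $\sum_j|c_j|\lesssim|\hat v|$, which proves the first two claims. The third follows from $\widehat{Tv}=\hat X\hat v+Yv_S$.
\end{proof}

We use $v\mapsto\hat v$ to transfer linear maps from $\cK_S$ to $\hat\cK_S$. For $\beta=1$ these spaces and $T$ are invariant under complex conjugation, so the shifts and changes of variables below are real.

\begin{lemma}\label{lem:small}
Let $X\in\mathcal M_g$, and suppose that $|z|\le N^{-\epsilon}$ on $\mathcal Z$ for a fixed $\epsilon>0$. Then $\sup_{v\in\cK_S}|v_S|/|v|\prec N^{-1/2}$.
\end{lemma}

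\begin{proof}
Put $\delta_j(S):=\sup_{v\in\cK_S}|(T^jv)_S|/|v|$. We claim that for $\gamma\le1/2$ and fixed $j\ge0$,
\begin{equation}\label{eq:descent}
\delta_{j+1}\prec N^{-\gamma}\text{ for all sets of fixed size}\quad\Longrightarrow\quad\delta_j\prec N^{-\gamma}\text{ for all sets of fixed size}.
\end{equation}
Since $q(T)=0$, we have $\delta_n\prec N^{-\epsilon}\delta_0$. So $n$ uses of \eqref{eq:descent} improve a bound on $\delta_0$ by $N^{-\epsilon}$, until $N^{-1/2}$ is reached. As $\delta_0\le1$, the lemma follows after finitely many rounds.

To prove \eqref{eq:descent}, fix $\xi>0$. Let $|S|=m$, and let $I=S\cup J$, where $J$ is disjoint from $S$ and has large fixed size $l$. We now use the block decomposition for $I$. Let $\Xi\in\F^{I\times I}$ be supported on $J\times S$, with $\|\Xi\|_{\rm HS}\le\vartheta:=N^{\gamma-1/2-\xi}$. Consider the families, indexed by $z\in\mathcal Z$,
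\[
\Sigma'(z):=\Sigma(z)-z^j(B-z)\Xi,\qquad\Sigma''(z):=\Sigma(z)(1-z^j\Xi)=\Sigma'(z)+z^jR(\hat X-z)^{-1}Y\Xi.
\]

The family $\Sigma'$ arises from $\Sigma$ by the shift $R\mapsto R+H$, where $H$ vanishes on $\hat\cK_I^\perp$ and
\[
H\hat v=\Xi(T^{j+1}v)_I-B\Xi(T^jv)_I,\qquad v\in\cK_I.
\]
This $H$ is independent of $R$, and $\|H\|\prec N^{-1/2-\xi}$ by hypothesis.

Next, let $\hat\cK'$ and $T'$ be the analogues of $\hat\cK_I$ and $T$ for $X^\top$; they depend only on $(\hat X,R)$. The family $\Sigma''$ arises from $\Sigma'$ by the shift $Y\mapsto Y+H'$, where $u^\top H'=-(T'^ju)^\top Y\Xi$ for $u\in\hat\cK'$ and $u^\top H'=0$ for $u\perp\hat\cK'$. This shift changes only the columns of $Y$ in $S$, and it depends on $Y$ only through the columns in $J$. As $\hat\cK'$ has bounded dimension and is independent of $Y$, we have $\|H'\|\prec\vartheta N^{-1/2}\le N^{-1/2-\xi}$.

Both shifts thus have bounded Cameron--Martin norm w.v.h.p., with respect to the Gaussian summands. Two uses of the Cameron--Martin formula and the Cauchy--Schwarz inequality give, for any measurable set $\cE$,
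\begin{equation}\label{eq:CM}
\Prob(\Sigma\in\cE)\lesssim\Prob(\Sigma''\in\cE)^{1/4}+N^{-D}.
\end{equation}

Put $\kappa:=\vartheta N^{-\xi}$. Let $\cE$ be the set of families for which there are $y_z\in\C^S$ such that
\[
u:=\sum_z\Sigma(z)^{-1}y_z\quad\text{and}\quad u':=\sum_zz^j\Sigma(z)^{-1}y_z\quad\text{satisfy}\quad|u_J|<\kappa|u'_S|.
\]
Since $\Xi^2=0$, passing from $\Sigma$ to $\Sigma''$ keeps $u'_S$ and replaces $u_J$ by $u_J+\Xi u'_S$. The possible vectors $u_J$ form a space of dimension at most $nm$. Let $Q$ project onto its orthogonal complement in $\C^J$. Then $\Sigma''\in\cE$ forces $|Q\Xi y|<\kappa$ for some unit $y\in\F^S$. For $\Xi$ uniform in the ball $\|\Xi\|_{\rm HS}\le\vartheta$, a net in $y$ bounds the probability of this by $C(\kappa/\vartheta)^{\beta(l-nm-m)}$. Averaging \eqref{eq:CM} over $\Xi$ and taking $l$ large gives $\Prob(\Sigma\in\cE)\lesssim N^{-D}$.

Finally, suppose a unit vector $v=\sum_z(X-z)^{-1}y_z\in\cK_S$ has $|(T^jv)_S|>N^{-\gamma+3\xi}$. At least half of all choices of $J$ have $|v_J|^2\le4l/N$. For these $\Sigma\in\cE$, because $u=v_I$ and $u'=(T^jv)_I$. By permutation invariance, $\Prob(\delta_j(S)>N^{-\gamma+3\xi})\lesssim N^{-D}$.
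\end{proof}

\subsection{A change of variables}
Let $\mathcal Z$ consist of the $z_i$ and their conjugates, and put $\epsilon=1/(20n)$. Choose $r\in[N^{-\epsilon},4^nN^{-\epsilon}]$ such that $\mathcal Z$ avoids $\{r\le|z|\le2r\}$. Define $\mu(z)=0$ for $|z|<r$ and $\mu(z)=-1/z$ for $|z|>2r$. Then
\[
\mu(T)=\frac1{2\pi\ii}\oint_{|z|=3r/2}(z-T)^{-1}\frac{\dif z}z,
\]
and $\Pi:=1+T\mu(T)$ is the spectral projection of $T$ for the points with $|z|<r$. From $q(T)=0$ we get $\|(z-T)^{-1}\|\lesssim|q(z)|^{-1}$, so $\|\mu(T)\|+\|\Pi\|\lesssim r^{-n}\le N^{1/20}$.

Let $E\hat v:=v_S$ and $\zeta_0:=\sqrt NR_0|_{\hat\cK_S}$. By independence $\|\zeta_0\|\prec1$. Lemma~\ref{lem:small}, applied to the points with $|z|<r$, gives $\|E\Pi\|\prec N^{-1/2+1/20}$. Let $\Omega$ be the event on which Lemma~\ref{lem:T} holds and
\[
(1+\|\zeta_0\|)(1+\|\mu(T)\|)+\sqrt N\|E\Pi\|\le N^{1/10}.
\]
Given $(\hat X,Y,R_0)$, the $\ell_{z_i}$ depend on $R$ only through $\sqrt NR|_{\hat\cK_S}$. This is a Gaussian vector of bounded dimension, with mean $\zeta_0$ and fixed scalar covariance. In the integral defining $W(B)$ substitute
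\[
\sqrt NR|_{\hat\cK_S}=\mathcal A_B\zeta:=\zeta+B\zeta\mu(T)-\sqrt NBE\Pi.
\]
The affine map $\mathcal A_B$ is invertible for $\|B\|\le N^{-1/4}$. With $\hat V(z)$ the lower block of $V(z)$, direct computation gives
\[
\Sigma(z)=(1+\mu(z)B)\big(-z+N^{-1/2}\zeta\hat V(z)\big),\qquad z\in\mathcal Z.
\]
So $B$ now enters only through $\log|\det(1+\mu(z_i)B)|$, the Jacobian of $\mathcal A_B$, and the Gaussian density at $\mathcal A_B\zeta$. These are smooth, and each derivative in $B$ costs $N^{1/10}$ times a polynomial in $\|\mathcal A_B\zeta-\zeta_0\|$. Differentiating and undoing the substitution, we find on $\Omega$
\[
|\partial^\alpha W(B)|^2\lesssim N^{|\alpha|/5}\,\E_{R_g}\prod_i(1+|\ell_{z_i}|)^2.
\]
Now \eqref{eq:log} completes the proof.\qed

\section{Proof of Proposition \ref{prop:step}}

Let $w$ be a polynomial invariant under $G\mapsto OGO^\top$ for real orthogonal $O$. Then
\[
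\Psi_w(A):=\E\big[\Phi(A+\tau G+\tau G')\,w(G)\big]
\]
is smooth and has the same invariance. Let $A^\sigma_{ab}$, $1\le\sigma\le\beta$, be the real coordinates of $A_{ab}$, and let $\partial^\sigma_{ab}$ be the corresponding derivatives. For a polynomial $P$ in these derivatives put $[P]:=\E(P\Psi_w)(A_\theta)$. We view a monomial as a directed multigraph, with an edge $a\to b$ of color $\sigma$ for each factor $\partial_{ab}^\sigma$. Relabeling the vertices does not change $[P]$.

\subsection{An a priori bound}
Let $P$ be a monomial with $k$ edges and vertices in a set $S$ of fixed size. Let $A_\theta^B$ be $A_\theta$ with its $S\times S$ block replaced by a deterministic $B$. Moving $P$ onto the density of $G'_{SS}$ and using \eqref{eq:log} bounds $|\E(P\Psi_w)(A_\theta^B)|$ by $CN^{3p+k/2}(1+\|B\|)^p\|w\|_2$. For $\|B\|\le N^{-1/3}$ we have the better bound
\begin{equation}\label{eq:apriori}
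|\E(P\Psi_w)(A^B_\theta)|\lesssim N^{3p+k/10}\|w\|_2.
\end{equation}
Indeed, treat each product in $\Phi$ separately, and take $R_g$ from $\tau G'$. Let $\varphi$ be a smooth cutoff in the block, equal to $1$ for norm at most $N^{-1/4}/2$ and to $0$ for norm at least $N^{-1/4}$. Split $W=\mathbf 1_\Omega\varphi W+(1-\mathbf 1_\Omega\varphi)W$. To the first part apply Proposition~\ref{prop:smooth}; the derivatives of $\varphi$ vanish w.v.h.p. In the second part move $P$ onto the density of $G'_{SS}$; this part vanishes w.v.h.p. The Cauchy--Schwarz inequality in $w$ gives \eqref{eq:apriori}.

Since all moments of the entries are finite, the right side of \eqref{eq:apriori} also bounds $[P]$. For the same reason, a cumulant expansion in one entry of $A_\theta$ can be truncated at a fixed order with error $O(N^{-D}\|w\|_2)$.

\subsection{Reduction to invariant operators}
Call $P$ \emph{$2$-regular} if each vertex has degree two, with loops counted twice, so that $P$ is a union of cycles. For such $P$ let $\bar P$ be the average of $P$ over all labelings of its vertices by $\{1,\dots,N\}$, injective or not. Each index is contracted exactly twice, so $\bar P$ is rotation invariant.

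\begin{lemma}\label{lem:ward}
There are operators $\cD_\theta=\cD^0_\theta+N^{-1/2}\cD^1_\theta$, independent of $w$, such that
\[
\partial_\theta\E\Psi_w(A_\theta)=[\cD_\theta]+O(N^{-D}\|w\|_2).
\]
Both parts are linear combinations, with bounded coefficients, of boundedly many $\bar P$ of bounded size. In $\cD_\theta^0$ each $P$ has four edges and at most two cycles, and the bounds depend only on $t$ and $\chi_0$.
\end{lemma}

\begin{proof}
Given a monomial with $k$ edges, a \emph{correction} means a series $\sum_{s\ge1}N^{-s/2}[Q_s]$. Here $Q_s$ is a combination of $O_s(1)$ monomials with at most $k+3s$ edges, with coefficients $O_s(1)$ that do not depend on $w$. By \eqref{eq:apriori} the $s$-th term is $O(N^{3p+k/10-s/5}\|w\|_2)$. All series are truncated at a fixed order, at cost $O(N^{-D}\|w\|_2)$.

Rotation invariance gives $\mathcal R\Psi_w=0$, where for $a\ne c$
\[
\mathcal R:=\sum_{\sigma,j}\big(A^\sigma_{cj}\partial^\sigma_{aj}-A^\sigma_{aj}\partial^\sigma_{cj}+A^\sigma_{jc}\partial^\sigma_{ja}-A^\sigma_{ja}\partial^\sigma_{jc}\big).
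\]
Let $a$ be a vertex of $P$, let $e$ be a half-edge at $a$, and let $c$ be a new vertex. Write $P_e$ for the graph with $e$ moved to $c$, and $P_{ee'}$ if another half-edge $e'$ at $a$ is moved too. The commutator with $\mathcal R$ moves one half-edge from $c$ to $a$, or from $a$ to $c$ with a minus sign. Thus $P_e\mathcal R\Psi_w=0$ reads
\[
[P]=\sum_{e'\ne e}[P_{ee'}]-\E(\mathcal RP_e\Psi_w)(A_\theta).
\]
Expand the last term in cumulants of the explicit entry of $A_\theta$. The second order terms cancel in pairs, since all real coordinates are uncorrelated and have the same variance. A cumulant of order $r\ge3$ carries a factor $N^{-r/2}$ and adds $r$ edges at $j$. All $j$ outside the existing vertices give the same value, with total coefficient $O(N^{-(r-2)/2})$. The other $j$ have coefficient $O(N^{-r/2})$. So the last term is a correction, and every monomial in its $Q_1$ has a vertex of degree three.

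If $a$ has degree one, the sum over $e'$ is empty. If it has degree $d\ge3$, it is split into vertices of degrees $d-2$ and $2$. Repeating this at all vertices of degree other than two, we get
\begin{equation}\label{eq:reduce}
[P]=\sum_\pi[\bar P_\pi]+\sum_{s\ge1}N^{-s/2}[Q_s].
\end{equation}
Here $\pi$ runs over the ways to pair the half-edges at each vertex, and $P_\pi$ has one vertex for each pair. Replacing $P_\pi$ by $\bar P_\pi$ changed only $Q_2$, since a fraction $O(1/N)$ of the labelings is not injective. The first sum is empty if $P$ has a vertex of odd degree, and every monomial in $Q_1$ has such a vertex.

Apply \eqref{eq:reduce} repeatedly to the corrections. A term with total prefactor $N^{-s/2}$ still has at most $k+3s$ edges, so finitely many rounds suffice. Up to the allowed error, $[P]$ becomes $\sum_\pi[\bar P_\pi]$ plus a combination of terms $[\bar Q]$ with coefficients $O(N^{-1/2})$. If $P$ has a vertex of odd degree, these coefficients are $O(N^{-1})$ and there is no leading term.

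Finally, let $\kappa_\alpha(\theta)$ be the joint cumulants of the real coordinates of $\sqrt N(A_\theta)_{ab}$. They are constant for $|\alpha|\le2$ and proportional to $\theta^{|\alpha|}$ otherwise. The cumulant expansion gives
\[
\partial_\theta\E\Psi_w(A_\theta)=\sum_{a,b}\sum_{|\alpha|\ge3}\frac{\kappa'_\alpha(\theta)}{\alpha!}N^{-|\alpha|/2}[\partial_{ab}^\alpha].
\]
The off-diagonal terms with $|\alpha|=3$ have total prefactor $O(N^{1/2})$ and vertices of odd degree, so they contribute only to $N^{-1/2}\cD_\theta^1$. So do the diagonal terms and those with $|\alpha|\ge5$. For $a\ne b$ and $|\alpha|=4$, each $P_\pi$ is a $4$-cycle or two $2$-cycles. These terms form $\cD^0_\theta$.
\end{proof}

\subsection{Summing the expansion}
Let $g=\sqrt{\beta N}G$, whose real coordinates are standard Gaussians. Integration by parts gives $\cD\Psi_w=\Psi_{\cD^*w}$, where $\cD^*$ is obtained from $\cD$ by replacing $\partial^\sigma_{ab}$ with
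\[
\tau^{-1}\sqrt{\beta N}\,\big(g^\sigma_{ab}-\partial/\partial g^\sigma_{ab}\big).
\]
If $\cD$ and $w$ are invariant, so is $\cD^*w$.

For a cycle $P$ of length $m$, the polynomial $H_P:=\bar P^*1$ is a constant times $N^{-m/2}$ times the Wick ordered trace of a product of $m$ matrices $g^\sigma$ or $(g^\sigma)^\top$. We claim that
\begin{equation}\label{eq:cycle}
\|H_P\|_q\le C_{m,t}\sqrt q,\qquad2\le q\le N.
\end{equation}
Write $g=m^{-1/2}(g_1+\dots+g_m)$ with independent copies $g_i$. The Wick ordered trace is $m^{m/2}$ times the conditional expectation, given $g$, of the same trace with $g_i$ in the $i$-th place. Given $g_2,\dots,g_m$, this trace divided by $N^{m/2}$ is Gaussian with variance at most $\prod_{i\ge2}\|g_i\|^2/N$. Since $\|g_i\|$ is $O(\sqrt N+\sqrt q)$ in $L^q$, \eqref{eq:cycle} follows.

For any cycles $P_i$, the polynomial $(\prod_i\bar P_i^*)1$ is the orthogonal projection of $\prod_iH_{P_i}$ onto the top Wiener chaos. Expand $\cD^*_{\theta_1}\cdots\cD^*_{\theta_k}1$, group the cycles by the factor they come from, and apply H\"older's inequality with $k$ exponents equal to $2k$. By \eqref{eq:cycle}, for $k\le k_0:=\lceil\log^2N\rceil$ and large $N$,
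\begin{equation}\label{eq:dyson}
\|\cD^*_{\theta_1}\cdots\cD^*_{\theta_k}1\|_2\le\big(C_1k+C_2N^{-1/2}k^{C_2}\big)^k\le(2C_1k)^k.
\end{equation}
Here $C_2$ may depend on $p$ and $D$, but $C_1$ depends only on $t$ and $\chi_0$.

Put $M_\theta(w):=\E[\Phi(X_\theta)w(G)]$. Lemma~\ref{lem:ward} says that
\[
M_{\theta'}(w)=M_\theta(w)+\int_\theta^{\theta'}M_s(\cD_s^*w)\,\dif s+O(N^{-D}\|w\|_2).
\]
Iterate this $k_0$ times, starting from $w=1$, and let $\theta_*:=1/(4eC_1)$. The $k$-th integral is over a simplex of volume at most $\theta_*^k/k!$. By \eqref{eq:dyson}, the integral of the $L^2$ norm of its weight is at most $2^{-k}$. So the terms evaluated at $\theta$ sum to at most $2\|\Phi(X_\theta)\|_2$, and the errors sum to $O(N^{-D})$. The last integral is $O(2^{-k_0}N^{3p})$, which is negligible.\qed

\section{Proof of Proposition \ref{prop:match}}

\subsection{Weak delocalization}
\begin{lemma}\label{lem:weak}
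Let $X\in\mathcal M$ and $|\mathcal Z|=n$. W.v.h.p., $|v(j)|\le N^{-1/(50n)}|v|$ for all $v\in\cK_{\{a\}}$ and $j\ne a$.
\end{lemma}

\begin{proof}
Enumerate $\mathcal Z$ as $z_1,\dots,z_n$. Let $\mathcal Y$ be the $n\times n$ block matrix with diagonal blocks $X-z_i$ and superdiagonal blocks $-1$. Put $v_1=v$ and $v_{i+1}=(T-z_i)v_i$, so that $v_{n+1}=0$. By Lemma~\ref{lem:T}, $\mathbf v=(v_1,\dots,v_n)$ has norm $O(|v|)$. The vector $\mathcal Y\mathbf v=((X-T)v_i)_i$ is supported on the copies of the index $a$.

Let $\mathcal H$ be the Hermitization of $\mathcal Y$, let $\eta=N^{-1/10}$ and $\cG=(\mathcal H-\ii\eta)^{-1}$. Write $\cG_{jk}$ for the $2n\times2n$ block belonging to the indices $j,k$. Applying $1=\cG\mathcal H-\ii\eta\cG$ to $(0,\mathbf v)$ and using $\eta\cG\cG^*=\Im\cG$ gives
\begin{equation}\label{eq:vj}
|v(j)|\lesssim\big(\|\cG_{ja}\|+(\eta\Tr\Im\cG_{jj})^{1/2}\big)|v|.
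\end{equation}
By permutation invariance, $\|\E\cG_{ja}\|\lesssim N^{-1/2}\eta^{-1}$ and
\[
\eta\,\E\Tr\Im\cG_{jj}=\frac2N\,\E\sum_i\frac{\eta^2}{s_i(\mathcal Y)^2+\eta^2}\lesssim\epsilon:=\eta^{1/(2n)}.
\]
For the last bound, \eqref{eq:std} lets us change each diagonal block by rank $O(N\epsilon)$ so that its inverse has norm at most $1/\epsilon$. The modified $\mathcal Y$ has an inverse of norm $O(\epsilon^{-n})$. So all but $O(N\epsilon)$ singular values of $\mathcal Y$ are $\gtrsim\sqrt\eta$.

It remains to show concentration. Put $x_k=\|\cG_{jk}\|$ and $y_k=\|\cG_{kj'}\|$, so that $\sum_k(x_k^2+y_k^2)\lesssim\eta^{-2}$. If resampling $X_{kl}$ changes it by $d$, the resolvent expansion bounds the change of $\cG_{jj'}$ by a constant times
\[
|d|(x_ky_l+x_ly_k)+|d|^2\eta^{-1}(x_k+x_l)(y_k+y_l).
\]
The sum of the squares over $k,l$ is $\prec N^{-1}\eta^{-6}$. The $L^q$ form of the Efron--Stein inequality \cite[Theorem 2]{BBLM} gives $\|\cG_{jj'}-\E\cG_{jj'}\|\prec N^{-1/5}$. Insert this into \eqref{eq:vj}.
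\end{proof}

\subsection{Matching many moments}
Fix a large $K$. The vectors of real mixed moments of orders $1,\dots,K$ of compactly supported laws form a convex set. The moment vector of $\chi$ lies in its closure. It is an interior point, since a supporting hyperplane would give a nonconstant polynomial $P\ge0$ with $\E P(\chi)=0$, and $\chi$ has a density. So for small $t$ there is a bounded $\chi_0$ such that $\chi':=\sqrt{1-t}\,\chi_0+\sqrt t\,g$ matches the moments of $\chi$ up to order $K$.

We change the off-diagonal law from $\chi$ to $\chi'$ along the segment of mixtures, and then the diagonal law. All these matrices lie in $\mathcal M$. The derivative of $\E\Phi$ along a segment is a sum of at most $N^2$ terms, each of which replaces $\chi$ by $\chi'$ in one entry. It suffices to show that one replacement changes $\E\prod_{i\le p}\ell_{z_i}$ by $O(N^{2p-cK})$, with $c=c(p)>0$.

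In the second stage the matrices lie in $\mathcal M_g$. For a diagonal entry $X_{aa}$ the claim therefore follows from Proposition~\ref{prop:smooth} with $S=\{a\}$ and Taylor's formula of order $K$. The exceptional events are handled by \eqref{eq:log}.

For an off-diagonal entry $X_{ab}$, condition on $X_{aa}$ and on all rows other than $a$. The product then depends only on $\sqrt NR|_{\hat\cK_{\{a\}}}$. In a suitable basis this is $\zeta=\sum_{j\ne a}\sqrt NX_{aj}u_j$, with $u_j\in\F^n$ and $n\le2p$. By Lemmas~\ref{lem:T} and \ref{lem:weak} we can arrange w.v.h.p.\ that
\[
\sum_{j\ne a,b}u_ju_j^*=1,\qquad\max_{j\ne a}|u_j|\le\delta:=CN^{-1/(50n)}.
\]
Let $\varphi$ be the characteristic function of the mixture. It satisfies $|\varphi(x)|\le e^{-c\min(|x|^2,1)}$, and it lies in $L^{1+1/\mathfrak a}$ by the Hausdorff--Young inequality. Hence $\int_\F|\varphi(sx)|^{1/(2s^2)}\dif x\lesssim1$ for small $s>0$. The function $\psi(y):=\prod_{j\ne a,b}\varphi(u_j^*y)$ therefore satisfies
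\[
|\psi(y)|\le e^{-c\min(|y|^2,\delta^{-2})},\qquad\int_{\F^n}|\psi|^{1/2}\le\prod_{j\ne a,b}\Big(\int_\F\big|\varphi(|u_j|x)\big|^{1/(2|u_j|^2)}\dif x\Big)^{|u_j|^2}\lesssim1.
\]
The middle step is the geometric Brascamp--Lieb inequality \cite{Bar}; indices with $u_j=0$ are omitted.

The replacement changes the characteristic function of $\zeta$ by at most $C|\psi(y)|\min(\delta|y|,1)^K$, which has integral $O(\delta^K)$. So the density of $\zeta$ changes by $O(\delta^K)$ uniformly. Since $\E|\zeta|^2\lesssim1$, the total variation distance is $\lesssim\inf_{M\ge1}(M^{2n}\delta^K+M^{-2})\lesssim\delta^{K/(n+1)}$. The Cauchy--Schwarz inequality and \eqref{eq:log} finish the proof.\qed

\appendix
\section{The Ginibre ensembles: Proof of Proposition \ref{prop:gin}}\label{app}

We work with the eigenvalues of $\sqrt NG$; this does not affect $\|\nabla h\|_{L^2}$. Let $e_N(u)=\sum_{k<N}u^k/k!$ and $\omega(z)=\exp(-c(|z|-\sqrt N)^2)$, with $c>0$ small. Then
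\begin{equation}\label{eq:eN}
e^{-(|z|^2+|w|^2)/2}\big|e_N(z\bar w)-\mathbf 1_{|zw|\le N}\,e^{z\bar w}\big|\lesssim\frac{\omega(z)\omega(w)}{1+|z-w|}.
\end{equation}
Indeed, put $\zeta=z\bar w/N$. The difference is a sum of $\zeta^kN^k/k!$ over $k\ge N$ if $|\zeta|\le1$, and over $k<N$ otherwise. The coefficients decrease away from $k=N$. Abel summation and the trivial estimate bound the sum by $C|z\bar w|^N(N!)^{-1}\min(|1-\zeta|^{-1},\sqrt N)$. Now use Stirling's formula, the inequality $x^2-1-2\log x\ge(x-1)^2$, and the identity $z-w=z(1-\bar\zeta)+w(|z|^2/N-1)$.

\subsection{Complex case}
The eigenvalues are determinantal with the projection kernel $K(z,w)=\pi^{-1}e^{-(|z|^2+|w|^2)/2}e_N(z\bar w)$. Put $J_q:=\iint|h(z)-h(w)|^q|K(z,w)|^2$, so that the variance is $J_2/2$. We claim that
\begin{equation}\label{eq:J}
J_q\lesssim\|\nabla h\|_{L^2}^q,\qquad q\ge2.
\end{equation}
By \eqref{eq:eN}, $|K|^2\lesssim e^{-|z-w|^2}+\omega(z)\omega(w)(1+|z-w|)^{-2}$. For the first term apply \eqref{eq:GN} to $h(\cdot+y)-h$. Split the second into measures $m_r$ on $\{r\le1+|z-w|<2r\}$, with $r$ dyadic. The marginals of $m_r$ have density $O(\omega/r)$, so they give mass $O(s/r)$ to any square of side $s$.

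Let $h_\lambda$ be the dyadic Littlewood--Paley pieces of $h$, and let $\epsilon_\lambda=\|\nabla h_\lambda\|_{L^2}$. Over a grid of squares $Q$ of side $1/\lambda$, the Plancherel--P\'olya inequality gives $\sum_Q\sup_{5Q}(|h_\lambda|+\lambda^{-1}|\nabla h_\lambda|)^q\lesssim\epsilon_\lambda^q$. Hence
\[
\|h_\lambda(z)-h_\lambda(w)\|_{L^q(m_r)}\lesssim\epsilon_\lambda\min(1,\lambda r)(\lambda r)^{-1/q}.
\]
Sum over $\lambda$ and take the $\ell^q$ norm in $r$. Young's inequality gives \eqref{eq:J}.

Let $K_s$ be the orthogonal projection onto $e^{sh/2}\operatorname{Ran}K$. Since $\E e^{s\sum h}=\det(Ke^{sh}K)$ on $\operatorname{Ran}K$, we have
\[
\partial_s^2\log\E e^{s\sum h}=-\tfrac12\Tr[h,K_s]^2,\qquad\partial_sK_s=\tfrac12[[h,K_s],K_s].
\]
By the Leibniz rule, the cumulant of order $k\ge2$ is a finite combination of traces $\Tr\prod_i\operatorname{ad}_h^{j_i}K$, with $\sum j_i=k$ and at least two $j_i\ne0$. As $\|K\|=1$ and $\|\operatorname{ad}_h^jK\|_{\rm HS}^2=J_{2j}$, for even $q$
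\[
\|L_N^{\rm Gin}(h)\|_q\lesssim\max_{1\le j\le q}J_{2j}^{1/(2j)}.
\]
The first bound in (i) follows from \eqref{eq:J}. The second follows from $J_{2j}\lesssim\|h\|_{L^\infty}^{2j-2}\int h^2$ after undoing the scaling. Finally, by \eqref{eq:eN}, $|K(z,w)|\gtrsim1$ for $|z-w|\le1$ in the bulk. The set of such pairs separated by $\sqrt N\partial U$ has measure $\gtrsim\sqrt N$, which gives the lower bound.

\subsection{Real case}
Assume $h(\bar z)=h(z)$ and $\|\nabla h\|_{L^2}+\|h\|_{L^\infty}\le1$. Let first $N$ be even. By \cite{BS}, the eigenvalues with $\Im z\ge0$ form a Pfaffian process with respect to the measure $\lambda$ given by area plus length on $\R$. The entries of its $2\times2$ kernel are $\mathsf D(z,w)$, $\mathsf S(z,w)$, $-\mathsf S(w,z)$ and an antisymmetric function $\mathsf I(z,w)$. With $\mathsf w(z)=e^{-z^2/2}\operatorname{erfc}(\sqrt2|\Im z|)^{1/2}$ and real $x,y$,
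\begin{align*}
\sqrt{2\pi}\,\mathsf D(z,w)&=(w-z)\mathsf w(z)\mathsf w(w)e_{N-1}(zw),\\
\sqrt{2\pi}\,\mathsf S(z,x)&=\mathsf w(z)\Big(e^{-x^2/2}e_{N-1}(zx)+\frac{z^{N-1}}{(N-2)!}\int_0^xu^{N-2}e^{-u^2/2}\dif u\Big),\\
\mathsf I(x,y)&=\int_x^y\mathsf S(u,y)\,\dif u+\tfrac12\operatorname{sgn}(x-y).
\end{align*}
For $\Im w>0$ one has $\mathsf S(z,w)=\ii\mathsf D(z,\bar w)$ and $\mathsf I(w,z)=\ii\mathsf S(\bar w,z)$.

Put $\psi(z)=(1+|\Im z|)^{-1/2}$, so that $|\mathsf w(z)|\lesssim\psi(z)e^{-|z|^2/2}$. Let $\cE_M=\{||z|-\sqrt N|\le M\}$ and
\[
k_M(z,w):=\mathbf 1_{|z-w|\le M}+\mathbf 1_{z,w\in\cE_M}\Big(\frac1{1+|z-w|}+\psi(z)\psi(w)\Big).
\]
On $\mathcal X:=\{\Im z\ge0,\ |z|\le\sqrt N+\log N\}$ all kernel entries are $O(k_{2\log N})$, up to negligible errors. For $\mathsf D(z,w)$ and $\mathsf D(z,\bar w)$ this follows from \eqref{eq:eN} and
\[
|z-w|\le|z-\bar w|\le|z-w|+2\min(\Im z,\Im w).
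\]
The first term of $\mathsf S(z,x)$ is covered by \eqref{eq:eN}, and the second is $O(\psi(z)\omega(z)\int_0^{|x|}\omega)$ by Stirling's formula. In particular $\mathsf I(x,y)=O(1)$. If $y\notin\cE_{2\log N}$, then $\mathsf S(u,y)$ is negligibly close to the standard Gaussian density at $u-y$, so $\mathsf I(x,y)$ has Gaussian decay. Antisymmetry covers $x\notin\cE_{2\log N}$. The same estimates bound the intensity $\mathsf S(z,z)$ by $C\omega(z)$ for $|z|\ge\sqrt N$. So all points lie in $\mathcal X$ w.v.h.p.

Let $\log N\le M\le C\log N$. The part of $\cE_M$ within distance $r$ of a given point, or of $\R$, has $\lambda$-measure at most $M^C(1+r)$. Dyadic summation gives, with integrals over $u\in\cE_M$,
\[
\int\psi^2\dif\lambda\le M^C,\quad\int\frac{\psi(u)\,\dif\lambda(u)}{1+|z-u|}\le M^C\psi(z),\quad\int\frac{\dif\lambda(u)}{(1+|z-u|)(1+|u-w|)}\le\frac{M^C}{1+|z-w|}.
\]
(In the second integral, split at $\Im u=\Im z/2$.) This proves the first of the bounds
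\begin{equation}\label{eq:k}
\int k_M(z,u)k_M(u,w)\,\dif\lambda(u)\le M^Ck_{2M}(z,w),\qquad\iint|h(z)-h(w)|^2k_M^2\,\dif\lambda\,\dif\lambda\le M^C.
\end{equation}
In the second bound, the part $|z-w|\le M$ follows from the Poincar\'e and trace inequalities on disks of radius $3M$. The part $(1+|z-w|)^{-2}$ with $z,w\notin\R$ follows as in \eqref{eq:J}, with $\mathbf 1_{\cE_M}$ in place of $\omega$. The remaining parts need only $|h|\le1$.

Let $\mathfrak C_k$ be the $k$-th cumulant measure of the points in $\mathcal X$, with non-real points counted twice, and let $h_i=h(z_i)$. The total count is $N$ w.v.h.p. So a monomial in $h_1,\dots,h_k$ that omits a variable has negligible integral against $\mathfrak C_k$. Up to a negligible error, the cumulant of $\sum h$ of order $k\ge2$ therefore equals
\[
-\frac12\int(h_1-h_2)^2\prod_{j=3}^k(h_j-h_1)\,\dif\mathfrak C_k.
\]
For a Pfaffian process, $\mathfrak C_k$ is a finite sum of terms in which some variables are identified and the density is a product of kernel entries around a cycle through the distinct variables. Integrate along the two arcs from $z_1$ to $z_2$ using \eqref{eq:k}. The cumulant is then $O((\log N)^{C_k})$, which proves (ii) for even $N$.

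Now let $N$ be odd, and let $G_N$ have standard real Gaussian entries. By deflation at a real eigenvalue \cite{EKS}, for $u\ge0$
\[
\E\sum_{x\in\R\cap\Spec G_{N+1}}u(x,\Spec G_{N+1}\setminus\{x\})=c_N\int_\R e^{-x^2/2}\,\E\big[|\det(G_N-x)|\,u(x,\Spec G_N)\big]\dif x.
\]
Evaluating the intensity at $0$ gives $c_N\E|\det G_N|=(2\pi)^{-1/2}$. Let $\mathcal B$ be the event that $\sum_{\Spec G_N}h$ differs by more than $N^\xi$ from the mean of $\sum_{\Spec G_{N+1}}h$, and let $Z=|\det G_N|/\E|\det G_N|$. Take $u=\mathbf 1_{|x|\le1}\mathbf 1_{\mathcal B}$. The left side is negligible by the even case. Nikolskii's inequality $\int_{-1}^1|P|\gtrsim N^{-2}|P(0)|$ for polynomials of degree $N$ then shows that $\E\mathbf 1_{\mathcal B}Z$ is negligible. Since $|\det G_N|$ is a product of independent chi variables with $1,\dots,N$ degrees of freedom, $\E Z^{-1/2}\lesssim N^C$. Hence $\Prob(\mathcal B)\le(\E\mathbf 1_{\mathcal B}Z)^{1/3}(\E Z^{-1/2})^{2/3}$ is negligible, and (ii) follows.\qed

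\begin{thebibliography}{99}
\bibitem{Bar} F. Barthe, On a reverse form of the Brascamp--Lieb inequality, Invent. Math. 134 (1998).
\bibitem{Bor} A. Borodin, CLT for spectra of submatrices of Wigner random matrices, Mosc. Math. J. 14 (2014).
\bibitem{BS} A. Borodin, C. D. Sinclair, The Ginibre ensemble of real random matrices and its scaling limits, Comm. Math. Phys. 291 (2009).
\bibitem{BBLM} S. Boucheron, O. Bousquet, G. Lugosi, P. Massart, Moment inequalities for functions of independent random variables, Ann. Probab. 33 (2005).
\bibitem{BD} J. Breuer, M. Duits, The Nevai condition and a local law of large numbers for orthogonal polynomial ensembles, Adv. Math. 265 (2014).
\bibitem{CEKh} G. Cipolloni, L. Erd\H os, O. Kolupaiev, The eigenvalues of i.i.d.\ matrices are hyperuniform, arXiv:2602.17628.
\bibitem{CEK} G. Cipolloni, L. Erd\H os, O. Kolupaiev, The non-Hermitian minor process, arXiv:2605.21265.
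\bibitem{CES1} G. Cipolloni, L. Erd\H os, D. Schr\"oder, Central limit theorem for linear eigenvalue statistics of non-Hermitian random matrices, Comm. Pure Appl. Math. 76 (2023).
\bibitem{CES2} G. Cipolloni, L. Erd\H os, D. Schr\"oder, Fluctuation around the circular law for random matrices with real entries, Electron. J. Probab. 26 (2021).
\bibitem{CES3} G. Cipolloni, L. Erd\H os, D. Schr\"oder, Mesoscopic central limit theorem for non-Hermitian random matrices, Probab. Theory Related Fields 188 (2024).
\bibitem{EKS} A. Edelman, E. Kostlan, M. Shub, How many eigenvalues of a random matrix are real?, J. Amer. Math. Soc. 7 (1994).
\bibitem{EK} L. Erd\H os, O. Kolupaiev, Beyond normal fluctuations in local laws for Wigner matrices, arXiv:2609.03924.
\bibitem{Ko} P. Kopel, Linear statistics of non-Hermitian matrices matching the real or complex Ginibre ensemble to four moments, arXiv:1510.02987.
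\bibitem{KMW} D. Kunisky, C. Moore, A. S. Wein, Tensor cumulants for statistical inference on invariant distributions, FOCS 2024.
\bibitem{LR} R. Lachi\`eze-Rey, From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes, arXiv:2606.22940.
\bibitem{LS} B. Landon, P. Sosoe, Almost-optimal bulk regularity conditions in the CLT for Wigner matrices, arXiv:2204.03419.
\bibitem{RS} B. Rider, J. W. Silverstein, Gaussian fluctuations for non-Hermitian random matrix ensembles, Ann. Probab. 34 (2006).
\bibitem{RV} B. Rider, B. Vir\'ag, The noise in the circular law and the Gaussian free field, Int. Math. Res. Not. (2007).
\bibitem{RuV} M. Rudelson, R. Vershynin, Delocalization of eigenvectors of random matrices with independent entries, Duke Math. J. 164 (2015).
\bibitem{RuV2} M. Rudelson, R. Vershynin, Small ball probabilities for linear images of high-dimensional distributions, Int. Math. Res. Not. (2015).
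\bibitem{SW} P. Sosoe, P. Wong, Regularity conditions in the CLT for linear eigenvalue statistics of Wigner matrices, Adv. Math. 249 (2013).
\bibitem{TV} T. Tao, V. Vu, Random matrices: universality of local spectral statistics of non-Hermitian matrices, Ann. Probab. 43 (2015).
\bibitem{Z} A. Zhang, Almost-optimal CLT for G$\beta$E via Lorentzian polynomials, arXiv:2610.24211.
\end{thebibliography}
\end{document}
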